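\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\Tan}{\mathrm{T}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Aub}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}

\begin{document}

\title[Periodic orbits just below the Ma\~n\'e critical value]{Infinitely many periodic orbits on every energy level just below the Ma\~n\'e critical value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a real-analytic Tonelli Lagrangian on the 2-sphere whose Ma\~n\'e critical value exceeds the energy of all constant curves. We prove that it has infinitely many periodic orbits on every energy level in an interval just below the critical value. This was previously known for almost every level. The number of orbits with period at most $T$ grows at least like $T/\log T$. On closed manifolds of any dimension with finite fundamental group, we obtain the same conclusion, with linear growth, for smooth Lagrangians whose Aubry set consists of finitely many hyperbolic periodic orbits. The proofs replace Struwe's monotonicity argument with a constrained minimax scheme.
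\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The periodic orbits with prescribed energy of a convex Lagrangian system are the critical points of the free-period action functional. Above the Ma\~n\'e critical value, this functional behaves like the length of a Finsler metric. Below it, the functional is unbounded from below, and the periods along a Palais-Smale sequence may diverge. On surfaces, local minimizers exist nonetheless. They were discovered by Taimanov \cite{Tai} for magnetic flows, studied further in \cite{CMP,AM1}, and realized by Asselle, Benedetti, and Mazzucchelli \cite{ABM} as components of minimal boundaries. Saddle points are harder to find. The general method, due to Contreras \cite{Con}, rests on Struwe's monotonicity argument \cite{Str} and discards a null set of energies. In this way Abbondandolo, Macarini, Mazzucchelli, and Paternain \cite{AMMP} proved that exact magnetic flows on surfaces have infinitely many periodic orbits on \emph{almost every} subcritical level, and Asselle and Mazzucchelli \cite{AM1} did the same for Tonelli Lagrangians. Removing the null set from statements of this kind is a well-known open problem, see for instance \cite{AABMT,AsBM}. In this paper we remove it on an interval adjacent to the critical value, for all real-analytic Tonelli Lagrangians on the 2-sphere.

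\subsection{The setting}
Let $M$ be a closed connected manifold of dimension at least two with finite fundamental group. Let $L:\Tan M\to\R$ be a Tonelli Lagrangian, that is, a smooth function that is fiberwise superlinear and has positive definite fiberwise Hessian. Its Euler-Lagrange flow preserves the energy $E(q,v)=\partial_vL(q,v)v-L(q,v)$. The periodic orbits with energy $e$ are the critical points of the free-period action
\[
\SSS_e(x)=\int_0^p \big(L(x(t),\dot x(t))+e\big)\,\diff t,\qquad x:\R/p\Z\to M,\quad p>0.
\]
We set $e_0(L):=\max E(\cdot,0)$. The Ma\~n\'e critical value $c(L)\geq e_0(L)$ is the smallest $e$ for which $\SSS_e$ is non-negative. Since $\pi_1(M)$ is finite, it equals the critical values of the universal cover and of the universal abelian cover. The energies in $(e_0(L),c(L))$ are called subcritical, and we always assume that this interval is not empty. The \textbf{Aubry set} is a compact invariant subset of $E^{-1}(c(L))$, whose properties are recalled in Section~\ref{s:wells}.

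We denote by $N_e(T)\in\{0,1,\dots,\infty\}$ the number of closed flow lines in $E^{-1}(e)$ with minimal period at most $T$. Iterates and time translations of an orbit are not counted separately.

\subsection{Results on the 2-sphere}
On $S^2$, Theorem~1.4 in \cite{ABM} provides infinitely many periodic orbits on every level slightly above $c(L)$, where the Palais-Smale condition holds. Our main result is its subcritical counterpart.

\begin{thm}\label{t:sphere}
Let $M$ be the 2-sphere or the real projective plane, and $L:\Tan M\to\R$ a real-analytic Tonelli Lagrangian with $e_0(L)<c(L)$. There exists $c_-(L)<c(L)$ such that every energy level $e\in(c_-(L),c(L))$ contains infinitely many periodic orbits. More precisely,
\[
\liminf_{T\to\infty}\, N_e(T)\,\frac{\log T}{T}>0,\qquad\forall e\in(c_-(L),c(L)).
\]
\end{thm}

No non-degeneracy, transversality, or genericity is assumed. The levels in Theorem~\ref{t:sphere} are not of contact type, because they carry a minimal boundary with negative action \cite[Theorem~1.1]{ABM}. Therefore the compactness theorem of \cite{Con} does not apply to them.

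Theorem~\ref{t:sphere} solves only part of the problem mentioned above. We do not reach the whole interval $(e_0(L),c(L))$, we do not treat the level $c(L)$ itself, and for Lagrangians that are merely smooth we need the hypothesis of the next theorem.

\subsection{Results in arbitrary dimension}
Asselle and Mazzucchelli \cite{AM2} showed that, in any dimension, a suitable perturbation by a potential creates infinitely many periodic orbits on every level just above the critical value, and on almost every level just below it. The following statement covers every level just below it.

\begin{thm}\label{t:hyperbolic}
Let $M$ be a closed manifold with finite fundamental group, and $L:\Tan M\to\R$ a smooth Tonelli Lagrangian with $e_0(L)<c(L)$ whose Aubry set is a finite union of hyperbolic periodic orbits. There exists $c_-(L)<c(L)$ such that
\[
\liminf_{T\to\infty}\, \frac{N_e(T)}{T}>0,\qquad\forall e\in(c_-(L),c(L)).
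\]
\end{thm}

The stable and unstable manifolds of the Aubry set are not required to meet transversely, and are even allowed to coincide.

Both proofs use the same device. For $e$ slightly below $c(L)$, we subtract from $L$ a small 1-form chosen so that all periodic orbits near the Aubry set acquire zero action. We call the resulting functional the excess. On a sublevel set of the excess, a bound on $\SSS_e$ gives a bound on the period, and compactness is restored. The price is that a minimax performed in such a sublevel set could stop at its boundary. If this happened for energies tending to $c(L)$, the constrained critical points would converge to a periodic orbit or break into finitely many orbits asymptotic to the Aubry set. By Sard's theorem, the total actions of such limits form a null set, which we avoid when choosing the sublevel set. Thus we discard a null set of values of an auxiliary parameter, instead of a null set of energies.

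Several ingredients have earlier sources. Attaching a fixed homotopy to a high iterate goes back to Bangert \cite{Ban} and Bangert and Hingston \cite{BH}. The breaking of sequences into chains of homoclinics is familiar from S\'er\'e's work \cite{Ser}. A different argument with two Lyapunov functions, credited there to Abbondandolo and Majer, is used at low energies in \cite{AsBM}. The foliation of Section~\ref{s:foliation} is a local analogue of Gol\'e's ghost circles \cite{Gol}.

\subsection{Organization of the paper}
In Section~\ref{s:minimax} we set up the constrained minimax scheme and prove a general multiplicity criterion. We apply it in Section~\ref{s:hyperbolic} to prove Theorem~\ref{t:hyperbolic}, and in Section~\ref{s:analytic} to prove Theorem~\ref{t:sphere}. Section~\ref{s:magnetic} contains an application to closed curves with prescribed geodesic curvature.

\section{A minimax scheme with bounded excess}\label{s:minimax}

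\subsection{Wells around the Aubry set}\label{s:wells}
We write $c:=c(L)$. We regard 1-forms as functions on $\Tan M$. For a function $h$ on $\Tan M$ and a curve $x$ in $M$, we set $\tilde x:=(x,\dot x)$ and $\int_xh:=\int h(\tilde x(t))\,\diff t$. If $\varsigma$ is a smooth 1-form, the Tonelli Lagrangian $L-\varsigma$ has the same energy function as $L$, and its flow depends on $\varsigma$ only through $\diff\varsigma$. Its free-period action is
\[
\SSS_e^\varsigma(x):=\SSS_e(x)-\int_x\varsigma.
\]

We modify $L$ outside $\{E\leq c+1\}$ so that it becomes fiberwise quadratic at infinity \cite[Proposition~18]{CIPP}. This does not affect the critical value, the Aubry set, or the orbits with energy close to $c$. Each $\SSS_e^\varsigma$ is then a $C^{1,1}$ functional on $W^{1,2}(\R/\Z,M)\times(0,\infty)$, where the second factor is the period. On the loops with period in a given compact subinterval of $(0,\infty)$, it has bounded sublevel sets and satisfies the Palais-Smale condition \cite{Abb}.

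We denote the Aubry set by $\Aub\subset E^{-1}(c)$, and use the following facts.
\begin{itemize}
\item The base projection is injective on $\Aub$ with Lipschitz inverse. The flow on $\Aub$ is chain recurrent, and its orbits have no conjugate points \cite{CI2}.
\item There is a $C^1$ critical subsolution $u:M\to\R$ that is strict outside the projection of $\Aub$ \cite{FS}. In other words, the continuous function
\[
\ell:=L+c-\diff u
\]
is non-negative and vanishes precisely on $\Aub$.
\end{itemize}
In particular, a loop $x$ satisfies $\SSS_c(x)=0$ if and only if it is a periodic orbit in $\Aub$.

In the rest of this section, $\Aub$ is the union of finitely many periodic orbits $\gamma_1,\dots,\gamma_N$. They are simple curves, and they are not constant since $c>e_0(L)$. We say that $L$ has \textbf{smooth separatrices} when there is a countable family $\Psi$ of smooth functions, defined on open subsets of $M$, with the following property. If an orbit $y$ outside $\Aub$ is asymptotic to $\Aub$ in the future, then there are arbitrarily large times $t$ at which, for some $\psi\in\Psi$,
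\begin{equation}\label{e:separatrix}
\partial_vL(\tilde y(t))=\diff\psi(y(t)),\qquad \int_t^{\infty}\ell(\tilde y(s))\,\diff s=(u-\psi)(y(t)).
\end{equation}
We require the same in the past, with the second equality replaced by $\int_{-\infty}^t\ell(\tilde y(s))\,\diff s=(\psi-u)(y(t))$.

Let $J\subset(e_0(L),c)$ be a set of energies accumulating at $c$. We write $\epsilon:=c-e$, and all limits $e\to c$ in this section are taken in $J$. Suppose that we are given a bounded open neighborhood $V\subset\Tan M$ of $\Aub$ and, for each $e\in J$, smooth 1-forms $\theta_e,\sigma_e$ and periodic orbits $\gamma_{1,e},\dots,\gamma_{N,e}$ of $L$ with energy $e$. We denote by $\Delta_e$ the convex hull of $\{0,\theta_e,\sigma_e\}$, and define the \textbf{excess} of a loop $x$ by
\[
\XX_e(x):=\SSS_e^{\theta_e}(x)=\int_x\ell_e,\qquad\text{where }\ \ell_e:=L+e-\theta_e-\diff u.
\]
These data form a \textbf{system of wells} over $J$ when the following conditions hold.
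\begin{itemize}
\item[(W1)] There is a 1-form $\theta$, equal to $1$ on $\Aub$, such that $\theta_e/\epsilon\to-\theta$, $\sigma_e/\epsilon\to0$, $\diff\theta_e\to0$, and $\diff\sigma_e\to0$ uniformly as $e\to c$. Moreover, $\gamma_{i,e}\to\gamma_i$ in $C^1$, and $\XX_e(\gamma_{i,e})=\int_{\gamma_{i,e}}\sigma_e=0$.
\item[(W2)] For each $\kappa\in(0,1]$, the only periodic orbits $x$ of $L-\kappa\sigma_e$ with energy $e$ and $\tilde x\subset V$ are the iterates of the $\gamma_{i,e}$. The critical circle of each iterate is a strict local minimizer of $\SSS_e^{\kappa\sigma_e}$.
\item[(W3)] There are a constant $C$ and, for each $\eta>0$, a neighborhood $V_\eta$ of $\Aub$ with the following property. Let $e$ be close enough to $c$, depending on $\eta$, and let $x$ be an orbit segment with energy $e$ of $L-\varsigma$, for some $\varsigma\in\Delta_e$, such that $\tilde x\subset V$. Then $|\int_x\ell_e|\leq C$. If both endpoints of $\tilde x$ lie in $V_\eta$, then $|\int_x\ell_e|\leq\eta$.
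\end{itemize}
The form $\sigma_e$ only serves to remove degenerate orbits near $\Aub$, and it will be zero in the hyperbolic case. The goal of this section is the following criterion.

\begin{prop}\label{p:criterion}
Assume that $L$ has smooth separatrices and admits a system of wells over $J$. Then $\liminf_{T\to\infty}N_e(T)/T>0$ for all $e\in J$ close enough to $c$.
\end{prop}

\subsection{The excess of periodic orbits}
By a connecting orbit we mean an orbit of $L$ outside $\Aub$ that is asymptotic to $\Aub$ both in the future and in the past. Let $\CC\subset\R$ consist of the actions $\SSS_c(x)$ of all periodic orbits $x$ with energy $c$, and of all finite sums $\int_{y_1}\ell+\dots+\int_{y_k}\ell$ over connecting orbits. Notice that $0\in\CC$.

\begin{lem}\label{l:sard}
If $L$ has smooth separatrices, then $\CC$ has measure zero.
\end{lem}

\begin{proof}
Let $y$ be a connecting orbit. There are times $t_-<t_+$ and functions $\psi_\pm\in\Psi$ such that $\partial_vL(\tilde y(t_\pm))=\diff\psi_\pm(y(t_\pm))$ and
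\[
\int_y\ell=\psi_-(y(t_-))+\int_{t_-}^{t_+}\big(L(\tilde y(t))+c\big)\,\diff t-\psi_+(y(t_+)).
\]
Let $h_\tau(q,q')$ be the minimum of $\int_xL$ over the curves $x$ joining $q$ to $q'$ in time $\tau$. It is a smooth function of $(\tau,q,q')$ on an open set that contains the data of all sufficiently short orbit segments with energy $c$. Divide $y|_{[t_-,t_+]}$ into $m$ pieces of equal duration, with $m$ large. The first variation formula shows that we obtain a critical point of the smooth function
\[
(q_0,\dots,q_m,\tau)\longmapsto\psi_-(q_0)+\sum_{i=0}^{m-1}\big(h_\tau(q_i,q_{i+1})+c\tau\big)-\psi_+(q_m),
\]
with critical value $\int_y\ell$. Periodic orbits are treated in the same way, with $q_m=q_0$ and without $\psi_\pm$. A sum of critical values of several functions is a critical value of their sum in separate variables. Therefore, $\CC$ consists of critical values of countably many smooth functions on finite-dimensional manifolds, and Sard's theorem applies.
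\end{proof}

From now on we fix a system of wells over $J$.

\begin{lem}\label{l:values}
The following statements hold.
\begin{itemize}
\item[(i)] There is $\delta>0$ such that, for $e$ close to $c$ and $\varsigma\in\Delta_e$, every periodic orbit $x$ of $L-\varsigma$ with energy $e$ and $\tilde x\not\subset V$ has excess $\XX_e(x)\geq\delta$.
\item[(ii)] Let $e_j\to c$, $\varsigma_j\in\Delta_{e_j}$, and let $x_j$ be a periodic orbit of $L-\varsigma_j$ with energy $e_j$. If $\XX_{e_j}(x_j)\to\beta\in\R$, then $\beta\in\CC$.
\end{itemize}
\end{lem}

\begin{proof}
All the orbits involved lie in a fixed compact subset of $\Tan M$ that avoids the zero section. On this set, by (W1), $\ell_e$ converges uniformly to $\ell$, and the Euler-Lagrange vector fields of the $L-\varsigma$ converge uniformly to the one of $L$. In particular, the periods of the periodic orbits are bounded away from zero.

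Choose an open neighborhood $V'$ of $\Aub$ with closure in $V$, and $m>0$ such that $\ell\geq2m$ outside $V'$. Let $t_0>0$ be a lower bound both for the periods and for the time needed to travel from the complement of $V$ to $V'$. We set $\delta:=mt_0/2$, and choose a compact neighborhood $V''\subset V'\cap V_\delta$ of $\Aub$. There is $m'>0$ such that, for $e$ close to $c$, along our orbits we have $\ell_e\geq m$ outside $V'$ and $\ell_e\geq m'$ outside $V''$.

Let $x$ be as in (i), with period $p$. If $\tilde x$ avoids $V''$, then $\XX_e(x)\geq\max\{2\delta,m'p\}$. Otherwise, consider the components of $\{t\in\R/p\Z\ |\ \tilde x(t)\notin V''\}$ on which $\tilde x$ leaves $V$. We call them excursions, and denote their number by $k\geq1$. The integral of $\ell_e$ over an excursion is at least $2\delta$, and at least $m'$ times its duration. The $k$ remaining arcs of $\tilde x$ lie in $V$ and have endpoints in $V_\delta$, so by (W3) each of them contributes at least $-\delta$. Hence
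\begin{equation}\label{e:excursions}
\XX_e(x)\geq k\delta,\qquad m'\cdot(\text{total duration of the excursions})\leq 2\XX_e(x).
\end{equation}
This proves (i).

We now prove (ii), passing to subsequences when needed. If $\tilde x_j\subset V$, then (W3) applied to the iterates of $x_j$ gives $\XX_{e_j}(x_j)=0$, and so $\beta=0$. If the periods are bounded, $x_j$ converges to a periodic orbit with energy $c$ and action $\beta$. In the remaining case, \eqref{e:excursions} shows that the times at which $\tilde x_j\notin V$ are covered by a bounded number of intervals of bounded length. We group the intervals that remain at bounded distance from one another. This gives $R_0>0$ and times $t_j^1,\dots,t_j^k$ with the following properties: $\tilde x_j(t_j^i)\notin V$, the arcs between cyclically consecutive times have diverging duration, and $\tilde x_j(t)\in V$ whenever $t$ is at distance at least $R_0$ from all the $t_j^i$.

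The curves $x_j(t_j^i+\cdot)$ converge in $C^1_{\mathrm{loc}}$ to orbits $y_i$ of $L$ outside $\Aub$. By (W3), the integrals of $\ell\circ\tilde y_i$ over $[R_0,R]$ and $[-R,-R_0]$ are at most $C$ for every $R>R_0$. The function $\ell\circ\tilde y_i$ is thus non-negative, integrable, and uniformly continuous, and so it tends to zero at $\pm\infty$. Therefore $y_i$ is a connecting orbit.

Given $\eta>0$, take $R>R_0$ so large that $\tilde y_i(\pm R)$ lies in the interior of $V_\eta$ and the integral of $\ell\circ\tilde y_i$ outside $[-R,R]$ is at most $\eta$, for all $i$. We cut $x_j$ at the times $t_j^i\pm R$ and apply (W3) to the $k$ long arcs. As $j\to\infty$, we obtain
\[
\Big|\beta-\sum_{i=1}^k\int_{y_i}\ell\,\Big|\leq 2k\eta.
\]
Since $\eta$ is arbitrary, $\beta\in\CC$.
\end{proof}

\subsection{The constrained minimax}
The next estimate holds for all loops, and not only for orbits. It is the source of compactness.

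\begin{lem}\label{l:period}
For $e$ close to $c$, $\kappa\in[0,1]$, and $b\geq0$, every loop $x$ with period $p$ and $\XX_e(x)\leq b$ satisfies
\[
\epsilon\, p\leq 4\big(2b-\SSS_e^{\kappa\sigma_e}(x)\big).
\]
\end{lem}

\begin{proof}
The function $\ell$ is superlinear, and $\theta=1$ on its zero set. Hence there is $K>0$ such that $|v|\leq K(1+\ell)$ and $\theta\geq\frac34-K\ell$ on $\Tan M$. By (W1), there is $K'>0$ such that, for $e$ close to $c$,
\[
\kappa\sigma_e-\theta_e\geq\epsilon\big(\tfrac12-K'\ell\big),\qquad \theta_e+\epsilon\leq K'\epsilon\,(1+\ell).
\]
We integrate along $x$, and recall that $\int_x\ell=\SSS_c(x)\geq0$. We obtain
\[
b-\SSS_e^{\kappa\sigma_e}(x)\geq\epsilon\big(\tfrac p2-K'\SSS_c(x)\big),\qquad
\SSS_c(x)\leq b+K'\epsilon\big(p+\SSS_c(x)\big).
\]
For small $\epsilon$, the second inequality gives $\SSS_c(x)\leq 2b+2K'\epsilon p$. The first one then gives $b-\SSS_e^{\kappa\sigma_e}(x)\geq\frac14\epsilon p-b$.
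\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:criterion}]
Let $d$ be the order of $\pi_1(M)$. The iterates $\gamma_{1,e}^d$ and $\gamma_{1,e}^{2d}$ are contractible, so they are joined by a path $(\zeta_r)_{r\in[0,1]}$ of loops based at $\gamma_{1,e}(0)$. We choose such a path for $\gamma_1$, and transport it by diffeomorphisms close to the identity that send $\gamma_1$ to $\gamma_{1,e}$, adjusting the periods. Then, for some $\beta_0>0$ independent of $e$,
\[
\SSS_e^\varsigma(\zeta_r)\leq\beta_0,\qquad\forall r\in[0,1],\ \varsigma\in\Delta_e.
\]
By Lemma~\ref{l:sard}, we can fix $\beta>\beta_0$ outside $\CC$. By Lemma~\ref{l:values}(ii), there is $\eta\in(0,\beta)$ such that, for all $e$ close to $c$,
\begin{equation}\label{e:gap}
\text{no }\SSS_e^\varsigma\text{ with }\varsigma\in\Delta_e\text{ has a critical point in }\{|\XX_e-\beta|\leq\eta\}.
\end{equation}
We fix such an $e\in J$, close enough to $c$ for the previous lemmas to apply. We write $\gamma:=\gamma_{1,e}$ and $a:=\SSS_e(\gamma)=\int_\gamma\theta_e$. By (W1), $a<0$.

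Let $\kappa\in(0,1]$ and $f:=\SSS_e^{\kappa\sigma_e}$. For $n\geq1$, let $\PP_n$ be the set of continuous paths in $\{\XX_e<\beta\}$ from $\gamma^{n+d}$ to $\gamma^{n+2d}$, and set
\[
s:=\inf_{P\in\PP_n}\max f\circ P.
\]
Since $\XX_e(\gamma)=0$, the concatenations $\gamma^n*\zeta_r$ form a path in $\PP_n$. By (W2), the critical circle of $\gamma^{n+d}$ is a strict local minimizer of $f$. Together with the Palais-Smale condition, this gives small neighborhoods of the circle on whose boundary $\inf f>f(\gamma^{n+d})$. Therefore
\begin{equation}\label{e:levels}
(n+d)a<s\leq na+\beta_0.
\end{equation}
We take $n$ so large that $na+\beta_0\leq-2$, and consider the set
\[
\mathcal K:=\{\XX_e\leq\beta+\eta\}\cap\{|f-s|\leq1\}.
\]
On $\mathcal K$ the period is bounded from above by Lemma~\ref{l:period}. It is bounded away from zero because $f\leq-1$ and the Lagrangian is bounded from below. Hence all the functionals $\tau\XX_e+(1-\tau)f$, with $\tau\in[0,1]$, satisfy the Palais-Smale condition on $\mathcal K$.

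These functionals have the form $\SSS_e^\varsigma$ with $\varsigma\in\Delta_e$. By \eqref{e:gap}, on $\mathcal K\cap\{\XX_e\geq\beta-\eta\}$ the segment joining $\nabla f$ and $\nabla\XX_e$ thus stays at a uniformly positive distance from the origin. The point $w$ of this segment that is closest to the origin satisfies
\[
\langle\nabla f,w\rangle\geq\|w\|^2,\qquad\langle\nabla\XX_e,w\rangle\geq\|w\|^2.
\]
We patch together $-w$ and $-\nabla f$ with a partition of unity. This gives a bounded, locally Lipschitz vector field supported in $\mathcal K$ whose flow does not increase $f$, does not increase $\XX_e$ on $\{\XX_e\geq\beta-\eta/2\}$, and fixes $\gamma^{n+d}$ and $\gamma^{n+2d}$. Moreover, it is a negative pseudo-gradient of $f$ on $\{\XX_e\leq\beta\}\cap\{|f-s|\leq1/2\}$. Its flow is complete and preserves $\PP_n$. Let $Z$ be the set of critical points of $f$ in $\{\XX_e\leq\beta\}\cap f^{-1}(s)$. By the usual deformation argument, for each open neighborhood $\WW$ of $Z$ there is a path in $\PP_n$ contained in $\{f<s\}\cup\WW$.

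We claim that $Z$ contains an orbit $x$ with $\tilde x\not\subset V$. Otherwise, by (W2), $Z$ consists of local minimizers of $f$, and we can choose $\WW$ disjoint from $\{f<s\}$. By \eqref{e:levels} the above path starts in $\{f<s\}$, and by connectedness it stays there. This contradicts the definition of $s$.

Now let $\kappa\to0$. The orbits just found have energy $e$ and periods in a fixed compact subinterval of $(0,\infty)$. A subsequence converges to a periodic orbit $x_n$ of $L$ with energy $e$ such that
\[
\tilde x_n\not\subset V,\qquad\XX_e(x_n)\leq\beta,\qquad(n+d)a\leq\SSS_e(x_n)\leq na+\beta_0.
\]
Write $x_n=y_n^{m_n}$, where $y_n$ is not iterated. By Lemma~\ref{l:values}(i), $m_n\leq\beta/\delta$. The action bounds show that a given pair $(y_n,m_n)$ occurs for at most $d+1+\beta_0/|a|$ values of $n$. So each closed flow line occurs for a bounded number of values of $n$. Finally, by Lemma~\ref{l:period}, the period of $x_n$ is $O(n)$.
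\end{proof}

\section{The hyperbolic case}\label{s:hyperbolic}

Let $\gamma$ be a hyperbolic periodic orbit in $\Aub$ with minimal period $p$. It belongs to a smooth family of hyperbolic periodic orbits $\gamma_e$ with energy $e$, and
\begin{equation}\label{e:derivative}
\SSS_e(\gamma_e)=(e-c)\,p+o(|e-c|).
\end{equation}
Since $\gamma$ has no conjugate points, its weak stable and unstable bundles are its Green bundles, and so they are transverse to the vertical \cite{CI1}. Thus, for $e$ close to $c$, the Legendre transform of the local stable manifold of $\gamma_e$ is the graph of a smooth closed 1-form $\lambda_e$. This form is defined on a fixed tubular neighborhood $U$ of $\gamma$, and depends continuously on $e$. By the Fenchel inequality,
\begin{equation}\label{e:fenchel}
L+e-\lambda_e\geq0\qquad\text{on }\Tan U,
\end{equation}
with equality precisely on the local stable manifold.

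Since $\int_\gamma\lambda_c=\SSS_c(\gamma)=0$, we have $\lambda_c=\diff\psi_c$ for a smooth function $\psi_c$. The function $\psi_c-u$ is constant along $\gamma$, and we normalize it to vanish there. On the local stable manifold of $\gamma$ we have $\ell=\diff(\psi_c-u)$. Hence \eqref{e:separatrix} holds with $\psi=\psi_c$ for all orbits converging to $\gamma$ in the future. The unstable manifold is handled in the same way.

\begin{proof}[Proof of Theorem~\ref{t:hyperbolic}]
We have just seen that $L$ has smooth separatrices. By Proposition~\ref{p:criterion}, it is enough to construct a system of wells over an interval ending at $c$. We work near one orbit $\gamma$ of $\Aub$. The global data are obtained by adding the forms and taking the union of the neighborhoods.

Let $\theta$ be a 1-form supported in $U$ that is closed on a smaller tubular neighborhood $U'$ and satisfies $\theta(\dot\gamma)\equiv1$. We set
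\[
\theta_e:=p^{-1}\SSS_e(\gamma_e)\,\theta,\qquad\sigma_e:=0.
\]
Condition (W1) follows from \eqref{e:derivative}.

Let $V\subset\Tan U'$ be a small neighborhood of $\tilde\gamma$. In $V$, the flow of $L-\varsigma$ is the flow of $L$ for all $\varsigma\in\Delta_e$. Let $x:[0,T]\to M$ be an orbit segment with energy $e$ and $\tilde x\subset V$, and let $D(t)$ be the distance from $\tilde x(t)$ to $\tilde\gamma_e$. By hyperbolicity, there are $C,\mu>0$, independent of $e$, $T$, and $x$, such that
\begin{equation}\label{e:decay}
D(t)\leq C\big(D(0)\exp(-\mu t)+D(T)\exp(-\mu(T-t))\big).
\end{equation}
In particular, the periodic orbits with energy $e$ in $V$ are the iterates of $\gamma_e$. By \eqref{e:fenchel}, a loop $x$ close to $\gamma_e^m$ satisfies $\SSS_e(x)\geq\int_x\lambda_e=\SSS_e(\gamma_e^m)$. Equality forces $x$ to be a closed orbit in the stable manifold, and thus a time translate of $\gamma_e^m$. This proves (W2).

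On $U'$, the closed form $\lambda_e-\theta_e$ has zero integral on $\gamma_e$. So it has a primitive $\psi_e$, which we can choose to converge uniformly to $\psi_c$. We have
\[
\ell_e=(L+e-\lambda_e)+\diff(\psi_e-u).
\]
The first summand is uniformly Lipschitz on $V$ and vanishes on $\tilde\gamma_e$. By \eqref{e:decay}, its integral along $x$ is $O(D(0)+D(T))$. The integral of the second summand is bounded. It is small when $e$ is close to $c$ and the endpoints of $x$ are close to $\gamma$, since $\psi_c-u$ vanishes on $\gamma$. This proves (W3).
\end{proof}

\section{The analytic case on the 2-sphere}\label{s:analytic}

In this section $M=S^2$, and $L$ is real-analytic in a neighborhood of $E^{-1}(c)$. An orbit in $\Aub$ may now be degenerate, and it may split into several orbits with different actions when the energy decreases. We will construct a form $\theta_e$, in general not closed near $\Aub$, that gives zero excess to all of them.

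\subsection{A foliation around a critical minimal boundary}\label{s:foliation}
Let $\gamma$ be a periodic orbit in $\Aub$ with minimal period $p$. It is a minimal boundary with energy $c$ in the sense of \cite{ABM}.

\begin{lem}\label{l:foliation}
There are $r>0$ and, for $e$ close to $c$, coordinates $(\varphi,z)\in\R/\Z\times(-3r,3r)$ around $\gamma$, depending analytically on $e$, with the following properties.
\begin{itemize}
\item[(i)] For $e=c$, we have $\gamma(t)=(t/p,0)$.
\item[(ii)] Let $X_e$ be the positive multiple of $\partial_\varphi$ with energy $e$, and $\lambda_e:=\partial_vL(\cdot,X_e)$. Then
\[
\diff\lambda_e=w(z,e)\,\rho(\varphi,z,e)\,\diff z\wedge\diff\varphi,
\]
where $w$ and $\rho$ are analytic, $\rho>0$, and $\int_0^1\rho\,\diff\varphi=1$.
\item[(iii)] Every periodic orbit with energy $e$ that is $C^1$-close to $\gamma$ and closes up after one turn is a circle $\{z=\mathrm{const}\}$.
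\end{itemize}
\end{lem}

\begin{proof}
Choose analytic coordinates $(\varphi,y)$ with $\gamma(t)=(t/p,0)$. Since $e>e_0(L)$, each ray in a tangent plane contains exactly one vector with energy $e$. The action of a graph $y(\varphi)$, parametrized with energy $e$, has the form $\int F_e(\varphi,y,y')\,\diff\varphi$, where $F_e$ is analytic and $\partial^2_{y'}F_e>0$. By the Maupertuis principle, the graph is an orbit if and only if
\[
\mathcal E_e(y):=\partial_yF_e-(\partial_{y'}F_e)'=0.
\]
The linearization of $\mathcal E_c$ at $y=0$ is a periodic Sturm-Liouville operator. It is non-negative, because $\gamma$ minimizes $\SSS_c$. Its first eigenvalue is simple and has a positive eigenfunction $\xi$, which we normalize in $L^2$. All its other eigenvalues are positive. By the implicit function theorem, for $(z,e)$ close to $(0,c)$ the system
\[
\mathcal E_e(y)=w\,\xi,\qquad\int_0^1y\,\xi\,\diff\varphi=z
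\]
has a unique small solution $(y_{z,e},w(z,e))\in C^2(\R/\Z)\times\R$. It depends analytically on $(z,e)$. It is also jointly analytic in $(\varphi,z,e)$, being a solution of an analytic ordinary differential equation. At $(z,e)=(0,c)$ we have $\partial_zy_{z,e}=\xi>0$, so $(\varphi,z)\mapsto(\varphi,y_{z,e}(\varphi))$ defines coordinates. Point (i) is clear, and (iii) follows from uniqueness.

Let $G(\varphi,z,z')$ be the expression of $F_e$ in the new coordinates. Then $\lambda_e=G\,\diff\varphi+\partial_{z'}G\,\diff z$, with both coefficients evaluated at $z'=0$. The coefficient of $\diff z\wedge\diff\varphi$ in $\diff\lambda_e$ is therefore the Euler-Lagrange expression of $G$ on a constant function, which equals $\mathcal E_e(y_{z,e})\,\partial_zy_{z,e}$. So (ii) holds with $\rho:=\xi\,\partial_zy_{z,e}$.
\end{proof}

Let $W(z,e)$ be the integral of $\lambda_e$ over the circle at height $z$. It is the action $\SSS_e$ of this circle parametrized with energy $e$, and
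\begin{equation}\label{e:W}
\partial_zW=w,\qquad W(\cdot,c)\geq0,\qquad W(0,c)=0,\qquad\partial_eW(0,c)=p.
\end{equation}
By Taylor's formula, the action of a graph $z(\varphi)$ parametrized with energy $e$ is
\[
\int\lambda_e+\int Q(\varphi,z,z',e)\,\diff\varphi,\qquad Q=\tfrac12m(\varphi,z,e)\,z'^2+O(z'^3),
\]
where $Q$ is analytic and $m>0$.

Let $\varsigma$ be a 1-form such that, on $\{|z|<r\}$ and for some function $g$,
\begin{equation}\label{e:g}
\diff(\lambda_e-\varsigma)=g(z)\,\rho\,\diff z\wedge\diff\varphi.
\end{equation}
For instance, $g=w(\cdot,e)$ when $\varsigma=0$. Set $I:=\partial_{z'}Q$. The graphs that are orbits of $L-\varsigma$ with energy $e$ are the solutions of
\begin{equation}\label{e:EL}
I'=\partial_zQ+g(z)\rho.
\end{equation}
Assume that $(z-z_0)g(z)\geq0$ for some $z_0\in(-r,r)$ and all $z$. We have $z'I=mz'^2+O(z'^3)$ and $\partial_zQ=O(z'^2)$. Hence, after reducing $r$, the solutions with $|z|,|z'|<r$ satisfy
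\begin{equation}\label{e:virial}
\big((z-z_0)I\big)'\geq C^{-1}\big(z'^2+(z-z_0)g(z)\big).
\end{equation}
Here $r$ and $C$ do not depend on $e$, $g$, or $z_0$.

\begin{lem}\label{l:strict}
Let $\varsigma$ satisfy \eqref{e:g}, with $(z-z_0)g(z)>0$ for all $z\neq z_0$ close to $z_0$. Let $\zeta$ be the circle $\{z=z_0\}$ parametrized with energy $e$. There is an annulus around $\zeta$ such that, for all $n\geq1$, the only minimizers of $\SSS_e^\varsigma$ among the loops winding $n$ times around it are the time translates of $\zeta^n$.
\end{lem}

\begin{proof}
Set $R:=\int_{z_0}^zg\rho\,\diff z$, which is positive for $z\neq z_0$ close to $z_0$. By \eqref{e:g}, the form $\alpha:=\lambda_e-\varsigma-R\,\diff\varphi$ is closed. We have
\[
L-\varsigma+e-\alpha=(L+e-\lambda_e)+R\,\diff\varphi.
\]
By the Fenchel inequality, $L+e-\lambda_e$ is non-negative and vanishes only at $X_e$. On $\{\diff\varphi\leq0\}$ it is bounded from below by a positive multiple of $1+|v|$. On a thin annulus $R$ is small, so the right-hand side is non-negative and vanishes only on $\tilde\zeta$. The integral of $\alpha$ along a loop depends only on its winding number.
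\end{proof}

\subsection{The Aubry set and its separatrices}

\begin{lem}\label{l:aubry}
The Aubry set is a finite union of periodic orbits. For each of them, there are $a>0$ and an integer $k\geq1$ such that
\begin{equation}\label{e:order}
w(z,c)=az^{2k-1}+O(z^{2k}).
\end{equation}
\end{lem}

\begin{proof}
We extend the vector field defined by $\Aub$ to a Lipschitz vector field on $S^2$. It has no zeros on the projection of $\Aub$. By the Poincar\'e-Bendixson theorem, a non-periodic orbit in $\Aub$ would spiral towards a periodic one. One turn of the spiral, closed up by a short transversal, would bound a trapping region which the orbit enters from outside. This contradicts the chain recurrence of $\Aub$. Hence all the orbits in $\Aub$ are periodic.

Let $\gamma$ be one of them. A periodic orbit of a flow on $S^2$ meets a transversal arc at most once, so the orbits of $\Aub$ near $\gamma$ close up after one turn. By Lemma~\ref{l:foliation}(iii), they are precisely the circles on which $W(\cdot,c)$ vanishes. By analyticity, either $\gamma$ is isolated in $\Aub$, or $W(\cdot,c)\equiv0$ and $\gamma$ lies in the interior of the projection of $\Aub$. Thus the union of the non-isolated orbits is open and closed in $S^2$. It carries a vector field without zeros, and so it is empty. By compactness, $\Aub$ contains finitely many orbits. Finally, \eqref{e:order} follows from \eqref{e:W}, since $W(\cdot,c)\not\equiv0$.
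\end{proof}

We will need McGehee's stable manifold theorem \cite[Theorem~1]{McG}, which reads as follows. Let $\mathrm{id}+(p_1,p_2)+O(k+1)$ be an analytic map near the origin of the $(z,\eta)$-plane, where $p_1,p_2$ are homogeneous polynomials of degree $k\geq2$. Assume that $p_1(z,0)<0$, $p_2(z,0)=0$, and $\partial_\eta p_2(z,0)>0$ for $z>0$. Then there is a sector $\{0<z\leq\delta,\ |\eta|\leq\delta'z\}$, with $\delta,\delta'>0$, in which the points whose forward orbit stays in the sector and converges to the origin form the graph of an analytic function of $z$.

\begin{lem}\label{l:separatrices}
The Lagrangian $L$ has smooth separatrices.
\end{lem}

\begin{proof}
We treat the orbits converging in the future to an orbit $\gamma$ of $\Aub$. The argument for the past is the same. For $e=c$ and $\varsigma=0$, Equation~\eqref{e:EL} is an analytic system
\begin{equation}\label{e:system}
z'=I/m+O(I^2),\qquad I'=w(z,c)\rho+O(I^2).
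\end{equation}
If $k=1$, its linearization is $z'=I/m$, $I'=a\rho z$, whose monodromy has positive entries and determinant one. Then $\gamma$ is hyperbolic, and the argument at the beginning of Section~\ref{s:hyperbolic} applies. We assume from now on that $k\geq2$.

Let $(z,I)$ be a non-zero solution that converges to zero. By \eqref{e:virial} with $z_0=0$, the product $zI$ is eventually strictly increasing, and hence negative. Up to changing the sign of both variables, $z>0>I$. Then $z$ is decreasing, and we can use it as a parameter. By \eqref{e:order} and \eqref{e:system},
\[
\frac{\diff (I^2)}{\diff z}=A\,z^{2k-1}+B\,I^2,
\]
where $A$ is bounded between two positive constants and $B$ is bounded. We integrate from $z=0$, and find that $Y:=I/z^k$ stays in a compact subset of $(-\infty,0)$.

In the variables $(z,Y)$ the system is still analytic, and reads
\[
z'=z^k\big(Y/m+O(z)\big),\qquad Y'=z^{k-1}\big(a\rho-kY^2/m+O(z)\big).
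\]
Set $b:=\int_0^1m(\varphi,0,c)^{-1}\diff\varphi$. The return map to $\{\varphi=0\}$ is
\[
(z,Y)\longmapsto\Big(z+z^k\big(bY+O(z)\big),\ Y+z^{k-1}\big(a-kbY^2+O(z)\big)\Big).
\]
Let $Y_*:=-\sqrt{a/(kb)}$, so that $a-kbY^2=-kb(Y+Y_*)(Y-Y_*)$. We pass to the variable $\eta:=Y-Y_*-\nu z$. The coefficient of $z^k$ in the increment of $\eta$ is an affine function of $\nu$ with slope $-(2k+1)bY_*\neq0$, and we choose $\nu$ so that it vanishes. The second component of the map becomes
\[
\eta\longmapsto\eta+z^{k-1}\big(\mu(z,\eta)\,\eta+O(z^2)\big),\qquad\mu=-kb(Y+Y_*)+O(z).
\]
So McGehee's theorem applies.

We claim that the successive returns $(z_n,\eta_n)$ of our solution eventually lie in McGehee's sector. Along them, $\mu$ is eventually larger than some $\mu_0>0$. If $|\eta_n|>\delta'z_n$ for a large $n$, then $|\eta_{n+1}|\geq(1+\frac12\mu_0z_n^{k-1})|\eta_n|$. Since $z_{n+1}<z_n$, the same holds at all later steps. However, $z_n\to0$ and $z_{n+1}/z_n=1-O(z_n^{k-1})$, so $\sum z_n^{k-1}=\infty$. Thus $\eta_n$ would be unbounded, which is not the case.

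Hence our solution eventually crosses $\{\varphi=0\}$ along an analytic arc that is a graph over $z$, and whose points converge to $\gamma$. Near any point of the arc, the orbits through the arc form, after the Legendre transform, a smooth Lagrangian graph $\diff\psi$. Countably many such functions $\psi$ suffice to cover the arc. Apply Stokes' theorem to the Liouville form on the Lagrangian strip swept out by a subarc under $n$ returns. The far end of the strip is a graph over an interval of $z$ that shrinks to a point, so its contribution vanishes as $n\to\infty$. It follows that $\int_0^\infty\ell-(u-\psi)$ is locally constant along the arc. After adding a constant to $\psi$, we obtain \eqref{e:separatrix}.
\end{proof}

\subsection{Subcritical energies}
Let $\gamma$ be an orbit of $\Aub$, and $e=c-\epsilon$ with $\epsilon>0$ small. We have $w(\cdot,e)=w(\cdot,c)+O(\epsilon)$ in $C^1$. Set
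\[
r_e:=K\epsilon^{1/(2k-1)},
\]
where $K$ is a large constant. By \eqref{e:order}, after reducing $r$, for all small $\epsilon$ we have
\begin{equation}\label{e:outer}
z\,w(z,e)>0,\qquad\partial_zw(z,e)>0,\qquad\text{if }r_e\leq|z|\leq r.
\end{equation}
Since $r_e^{2k}=o(\epsilon)$, Equations~\eqref{e:W} and \eqref{e:order} also give
\begin{equation}\label{e:inner}
w(z,e)=O(\epsilon),\qquad W(z,e)=-\epsilon\,p+o(\epsilon),\qquad\text{if }|z|\leq2r_e.
\end{equation}
The analytic function $w(\cdot,e)$ has finitely many zeros in $[-r,r]$, all of them in $(-r_e,r_e)$, and it changes sign at least once. When it changes sign more than once, a classical argument for twist maps applies.

\begin{lem}\label{l:two_minima}
If $e$ is close to $c$ and $w(\cdot,e)$ changes sign more than once in $[-r,r]$, then $\liminf_{T\to\infty}N_e(T)\log T/T>0$.
\end{lem}

\begin{proof}
The function $W(\cdot,e)$ has two strict local minimizers $z_-<z_+$ in $(-r_e,r_e)$. Let $W_*$ be the larger of the two corresponding values.

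Since $\partial_zw(0,c)\geq0$, a solution of the linearization of \eqref{e:system} with $z(0)=0$ and $I(0)>0$ has $z(1)>0$. Hence, for $e$ close to $c$, any two points $z,\bar z$ in a fixed neighborhood of $0$ in $\{\varphi=0\}$ are joined in one turn by a unique orbit with energy $e$ close to $\gamma$. Its action $h(z,\bar z)$ is smooth, and $\partial_1\partial_2h<0$. The critical points of
\[
h_n(z_1,\dots,z_n):=\sum_{i\in\Z/n\Z}h(z_i,z_{i+1})
\]
are the periodic orbits that close up after $n$ turns.

The constant sequences $z_\pm$ are critical points, and $\partial_1\partial_2h<0$. So the cube $[z_-,z_+]^n$ is positively invariant under the negative gradient flow of $h_n$. By Lemma~\ref{l:strict} with $\varsigma=0$, these two constant sequences are strict local minimizers. We join them by moving the coordinates one at a time, in order. Along this path, all the summands of $h_n$ except at most three are equal to $W(z_-,e)$ or $W(z_+,e)$. The mountain pass theorem in the cube provides a critical point with value in $(nW_*,nW_*+C]$, where $C$ is independent of $n$.

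A constant critical point has value $nW(z,e)$, where $z$ is one of the finitely many zeros of $w(\cdot,e)$. For large $n$, none of these values lies in the above interval. Thus, for each large prime $n$, we obtain a periodic orbit that first closes up after $n$ turns. Its period is $O(n)$, and the prime number theorem concludes the proof.
\end{proof}

\begin{lem}\label{l:wells}
Let $J$ be the set of energies $e<c$ close to $c$ such that, for every orbit of $\Aub$, the function $w(\cdot,e)$ changes sign exactly once in $[-r,r]$. If $J$ accumulates at $c$, there is a system of wells over $J$.
\end{lem}

\begin{proof}
As in Section~\ref{s:hyperbolic}, we work near one orbit $\gamma$ of $\Aub$. We take $r$ so small that the annuli around different orbits are disjoint. Let $z_0=z_0(e)$ be the point at which $w(\cdot,e)$ changes sign, and $\gamma_e$ the periodic orbit $\{z=z_0\}$. Notice that $w(\cdot,e)$ may have further zeros.

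Let $\chi_0(z)$ be a fixed cut-off function that equals $1$ on $[-r,r]$ and is supported in $[-2r,2r]$. Let $\chi(z)\in[0,1]$ be a cut-off function that equals $1$ on $[-r_e,r_e]$, is supported in $[-2r_e,2r_e]$, and is non-increasing in $|z|$. We define
\begin{align*}
\theta_e&:=\chi_0(z)\Big(W(z_0,e)+\int_{z_0}^z\chi(s)\,w(s,e)\,\rho(\varphi,s,e)\,\diff s\Big)\diff\varphi,\\
\sigma_e&:=-\epsilon^2\chi_0(z)\Big(\int_{z_0}^z\chi(s)\,(s-z_0)\,\rho(\varphi,s,e)\,\diff s\Big)\diff\varphi.
\end{align*}
By \eqref{e:inner}, the integral in the definition of $\theta_e$ is $O(\epsilon\, r_e)$, and $\diff\theta_e=O(\epsilon)$. So (W1) holds with $\theta:=p\,\chi_0\,\diff\varphi$, in the coordinates corresponding to $e=c$.

We choose a neighborhood $V$ of $\tilde\gamma$ so small that, for all $e$ close to $c$, the curves with lift in $V$ are positively oriented graphs with $|z|,|z'|<r$. A form $\varsigma=\tau\theta_e+\kappa\sigma_e\in\Delta_e$ satisfies \eqref{e:g} with
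\[
g=(1-\tau\chi)\,w+\kappa\epsilon^2\chi\cdot(z-z_0).
\]
Both summands, when non-zero, have the sign of $z-z_0$. Hence \eqref{e:virial} holds, and $|g|\geq(1-\chi)|w|$.

If $\tau=0$ and $\kappa>0$, then $z_0$ is the only zero of $g$. Integrating \eqref{e:virial} along a periodic orbit in $V$, we find that $z\equiv z_0$. Together with Lemma~\ref{l:strict}, this proves (W2).

It remains to prove (W3). Set $R:=\int_{z_0}^z(1-\chi)w\rho\,\diff z\geq0$. On $\{|z|<r\}$, the form $\lambda_e-\theta_e-R\,\diff\varphi$ is closed and has zero integral on $\gamma_e$. So it has a primitive $\psi_e$. We can choose the $\psi_e$ to converge uniformly, as $e\to c$, to a function that coincides with $u$ on $\gamma$. For a graph $x$ with energy $e$ and $\tilde x\subset V$, we have
\[
\int_x\ell_e=\int(Q+R)\,\diff\varphi+\big[\psi_e-u\big],
\]
where the bracket denotes the difference of the values at the endpoints. The function $R$ vanishes for $|z|\leq r_e$. For $|z|\geq r_e$, by \eqref{e:outer}, $(1-\chi)|w|$ is non-decreasing as $z$ moves away from $0$ on either side. Therefore, for constants $C,C'$ independent of $e$ and $\varsigma$,
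\[
0\leq Q+R\leq C\big(z'^2+|z-z_0|(1-\chi)|w|\big)\leq C\big(z'^2+(z-z_0)g\big),
\]
and \eqref{e:virial} shows that every orbit segment $x$ of $L-\varsigma$ in $V$ satisfies
\[
\Big|\int_x\ell_e\Big|\leq C'\big|\big[(z-z_0)I\big]\big|+\big|\big[\psi_e-u\big]\big|.
\]
The right-hand side is bounded. It is arbitrarily small when $e$ is close to $c$ and both endpoints of $\tilde x$ are close to $\tilde\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sphere}]
Let $M=S^2$, and let $J$ be as in Lemma~\ref{l:wells}. For the energies $e<c$ close to $c$ that are not in $J$, we apply Lemma~\ref{l:two_minima}. If $J$ does not accumulate at $c$, we are done. Otherwise, by Lemmas~\ref{l:aubry}, \ref{l:separatrices}, and \ref{l:wells}, Proposition~\ref{p:criterion} applies to all the energies in $J$ close to $c$.

If $M$ is the projective plane, we lift $L$ to $S^2$. This changes neither $e_0(L)$ nor $c(L)$. The projection is at most two-to-one on closed flow lines, and does not increase their minimal periods.
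\end{proof}

\begin{rem}
Analyticity is used in two essential ways. It gives the finite order of vanishing \eqref{e:order}, and through \eqref{e:inner} this forces all the orbits $\{z=\mathrm{const}\}$ that bifurcate from $\Aub$ to have negative action. It also gives the regularity of the separatrices that is needed for Sard's theorem. For a smooth Lagrangian, $W(\cdot,c)$ may be flat at $0$, and orbits with zero action may appear arbitrarily close to $\Aub$ at energies arbitrarily close to $c$. Our argument does not cover this situation.
\end{rem}

\section{Applications to curves with prescribed curvature on $S^2$}\label{s:magnetic}

Let $g$ be a real-analytic Riemannian metric on the oriented 2-sphere, with area form $\mu_g$. Let $f:S^2\to\R$ be a real-analytic function with zero mean that is not identically zero. We set
\[
r_0(g,f):=\sup_{\Omega}\frac{\int_\Omega f\,\mu_g}{\mathrm{length}(\partial\Omega)}>0,
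\]
where $\Omega$ ranges over the open subsets of $S^2$ with non-empty smooth boundary.

\begin{thm}
There exists $\delta>0$ such that, for every $r$ with $0<|r-r_0(g,f)|<\delta$, there are infinitely many distinct closed immersed curves with geodesic curvature $f/r$.
\end{thm}

\begin{proof}
By Hodge theory, $f\mu_g$ has a real-analytic primitive $\alpha$. Consider the Lagrangian $L(q,v)=\frac12g_q(v,v)-\alpha_q(v)$, which has $e_0(L)=0$. Its orbits with energy $r^2/2$ are the curves with speed $r$ and geodesic curvature $f/r$. A boundary $\partial\Omega$ parametrized with speed $r$ has action
\[
\SSS_{r^2/2}(\partial\Omega)=r\,\mathrm{length}(\partial\Omega)-\int_\Omega f\,\mu_g.
\]
When $r^2/2=c(L)$, this quantity is non-negative for all $\Omega$, so $c(L)>0$. By \cite[Theorem~1.1]{ABM}, it vanishes for some $\Omega$. Hence $c(L)=r_0(g,f)^2/2$. The statement follows from Theorem~\ref{t:sphere} for $r<r_0(g,f)$, and from \cite[Theorem~1.4]{ABM} for $r>r_0(g,f)$.
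\end{proof}

\end{document}
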